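# An effective form of Batyrev's boundedness conjecture, with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex klt Fano variety of dimension $n$ with $rK_X$ Cartier. We prove
$$(-K_X)^n\le r^{2^n-n-1}\big((2n)^{10}\log_2 2r\big)^{2^n-1}.$$
The exponent of $r$ is optimal, and so is the base $2$ of the doubly exponential growth in $n$. The bound also improves the Kollár–Miyaoka–Mori bound for Fano manifolds.

## 1. Introduction

Let $V(n,r)$ be the supremum of $(-K_X)^n$ over complex klt Fano $n$-folds with $rK_X$ Cartier. Batyrev conjectured that these varieties form a bounded family. This is now known, but the proofs give no explicit bound. We solve the effective problem: we bound $V(n,r)$ explicitly and determine its order of growth.

### Previous results

* **Finiteness.** Batyrev's conjecture was proved by Hacon–McKernan–Xu [HMX], after work of Nikulin, Alexeev, A. Borisov and McKernan. Birkar [B1] proved boundedness of $\epsilon$-lc Fano varieties. Neither theorem supplies explicit constants.
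* **Smooth varieties.** For Picard number one, Nadel, Campana and Kollár–Miyaoka–Mori obtained $(-K_X)^n\le (n(n+1))^n$. For arbitrary Picard number, the best bound I know is that of [KMM], in the form given in [De, Ch. 5]:
$$(-K_X)^n\le\big(3(2^n-1)(n+1)^{(n+1)(2^n-1)}\big)^n.\tag{1}$$
* **Low dimension.** Explicit bounds are known for $\epsilon$-lc surfaces (C. Jiang), Gorenstein canonical threefolds (Prokhorov), $\epsilon$-lc threefolds (Jiang–Zou [JZ], of order $\epsilon^{-4}$), and canonical fourfolds (Birkar [B2]).
* **Toric varieties.** Sharp doubly exponential bounds are known for canonical toric Fano varieties [BKN] and for fake weighted projective spaces of given index (Nill; Bäuerle [Bä]).

I know of no earlier explicit bound in arbitrary dimension for singular Fano varieties, even for $r=1$. This account of the literature is from memory.

### New results

Write $\lg=\log_2$.

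**Theorem 1.1.** *Let $(X,\Delta)$ be a projective klt pair of dimension $n\ge2$, and let $r$ be a positive integer such that $L=-r(K_X+\Delta)$ is an ample Cartier divisor. Put $r'=1$ if $\Delta=0$ and $r'=r$ otherwise, and set*
$$\Lambda=(2n)^{10}\,r\,r'\lg(2r).$$

1. *$L^n\le\Lambda^{2^n-1}$. Moreover, a multiple of $L$ embeds $X$ with degree at most $\Lambda^{2^n-1}$, and $r\Delta$ has degree at most $2r\Lambda^{2^n-1}$ in this embedding.*
2. *For every effective $D\sim_{\mathbb Q}-(K_X+\Delta)$,*
$$\operatorname{lct}(X,\Delta;D)\ge\big(\Lambda^{2^n-1}\lg\Lambda\big)^{-1}.$$

**Corollary 1.2.** *For $n\ge2$ and $r\ge1$,*
$$2r^{-n-1}(r^2+r)^{2^{n-1}}\le V(n,r)\le r^{2^n-n-1}\big((2n)^{10}\lg 2r\big)^{2^n-1}.$$
*Hence, for fixed $n$ and for fixed $r$ respectively,*
$$\lim_{r\to\infty}\frac{\log V(n,r)}{\log r}=2^n-n-1,\qquad \lg\lg V(n,r)=n+O(\log\log n).$$

For $r=1$ the upper bound is $(2n)^{10(2^n-1)}$. It is smaller than (1) for every $n\ge4$, and it allows Gorenstein canonical singularities. I do not claim optimality among smooth varieties, or a bound for $\epsilon$-lc varieties of unbounded index.

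### Method and credit

Andreatta, Chierici and Occhetta [ACO], building on Campana and [KMM], bound Picard numbers by the following induction. They form the fibration given by a chain relation, find horizontal rational curves of bounded degree, and control numerically the larger locus that these sweep out.

We run this induction with multiplicities of divisors in place of numerical classes of curves. The horizontal curves in [ACO] require a smooth variety and a fibration that is proper on an open set. We have neither. Proposition 4.1 produces the curves on the base instead, with degree controlled by a log canonical threshold on the fibre. Theorem 5.1 bounds the inverse of that threshold almost linearly in the degree of the fibre. These are the two main new steps.

Several other ideas are borrowed:

* Section 3 uses the differentiation method of Ein–Küchle–Lazarsfeld, the fibrations of Nakamaye and Hwang–Keum, and the successive minima of Ambro–Ito [AI].
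* Thresholds on fibres were used to bound volumes by C. Jiang and Birkar. Testing positivity on a curve that avoids the exceptional divisors follows Qi Zhang.
* The link between thresholds and monodromy goes back to Malgrange and Varchenko. Bounding a denominator by a Betti number is familiar from Fujino–Mori.

## 2. Preliminaries

We denote pullbacks of $L$ by $L$. A prime divisor $v$ over a variety is identified with its valuation, and $A_\Gamma(v)$ is its log discrepancy with respect to a $\mathbb Q$-divisor $\Gamma$. A pair is *sub-klt* if all log discrepancies are positive; its boundary need not be effective.

We use Kawamata–Viehweg and Nadel vanishing, Castelnuovo–Mumford regularity and Fujita approximation in their standard forms [La]. We also use the following results.

**(AS)** [K2, Thm. 5.8] Let $(X,\Delta)$ be projective klt of dimension $n$. Let $N$ be Cartier with $P=N-K_X-\Delta$ ample. If $P^{\dim S}\cdot S>\binom{n+1}2^{\dim S}$ for every positive-dimensional subvariety $S$, then $N$ is globally generated.

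**(MM)** (Miyaoka–Mori; [K1, II.5.8]) Let $Z$ be projective and $M$ nef. Let $C\to Z_{\rm reg}$ be a morphism from a smooth projective curve with $K_Z\cdot C<0$. Through every point of its image there is a rational curve $R$ with
$$M\cdot R\le 2\dim Z\,\frac{M\cdot C}{-K_Z\cdot C}.$$

**(Siu)** [La, 2.2.15] If $P,Q$ are nef $\mathbb Q$-divisors on a projective $m$-fold and $P^m>mP^{m-1}Q$, then $P-Q$ is big.

**(Béz)** [Fu, §12.2] Take $m$ sections of ample globally generated line bundles on a projective $m$-fold. The number of their isolated common zeros, counted with multiplicity, is at most the intersection number of the bundles.

From now on $(X,\Delta)$ is as in Theorem 1.1, and
$$a=\binom{n+1}2,\qquad H=(a+1)L.$$

**Lemma 2.1.** *The divisor $mL$ is globally generated for $m\ge a$, and $(n+1)H$ is very ample. There are an integer $1\le j\le r'(n+1)-1$ and effective integral divisors $\Theta_X,\Sigma\ge r\Delta$ such that*
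$$K_X+\Theta_X\sim jH,\qquad \Sigma\sim(j+n+1)H,\qquad \operatorname{Sing}X\subset\operatorname{Supp}\Sigma.$$

*Proof.* Global generation follows from (AS). By vanishing, $nH$ is $0$-regular with respect to $H$, so $(n+1)H$ is very ample [La, 1.8.22].

Choose a finite morphism $X\to\mathbb P^n$ given by sections of $H$. Its ramification divisor $R_X\sim K_X+(n+1)H$ contains $\operatorname{Sing}X$, by purity of the branch locus.

If $\Delta=0$, then $\mathcal O_X(-K_X+nH)$ is $0$-regular, by Kawamata–Viehweg vanishing for $\mathbb Q$-Cartier Weil divisors. It therefore has a nonzero section, which defines $\Theta_X$ with $j=n$.

Otherwise, choose $D_+\in|L+H|$ and put
$$\Theta_X=(r-1)R_X+r\Delta+D_+,\qquad j=(r-1)(n+1)+1.$$
In both cases take $\Sigma=\Theta_X+R_X$. ∎

**Lemma 2.2** (cf. [ADK, Prop. 4.5]). *Let $S$ be an integral variety of dimension $m$, with normalization $\nu:S^\nu\to S$. Let $\mathcal A$ be a line bundle on $S$. Every homomorphism $\psi:\Omega^m_S\to\mathcal A$ extends to a homomorphism $\mathcal O(K_{S^\nu})\to\nu^*\mathcal A$.*

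*Proof.* We may assume that $S$ is affine and $\mathcal A$ is trivial. It suffices to check regularity along each prime divisor $P\subset S^\nu$.

Choose $f_2,\dots,f_m\in\mathcal O(S)$ algebraically independent on $P$, and $f_1\in\mathcal O(S^\nu)$ of order one along $P$. Then $df_1\wedge\dots\wedge df_m$ generates the canonical sheaf at the generic point of $P$.

The map $g\mapsto\psi(dg\wedge df_2\wedge\dots\wedge df_m)$ is a derivation of $\mathcal O(S)$. By Seidenberg's theorem [Se], a derivation of a Noetherian domain containing $\mathbb Q$ preserves its integral closure. So its value on $f_1$ is regular. ∎

## 3. Chains of base loci

Fix a countable algebraically closed field $\mathbb C_0\subset\mathbb C$ over which all the above data are defined. Call a complex point of a $\mathbb C_0$-variety *very general* if it lies in no proper closed subset defined over $\mathbb C_0$.

The group $\operatorname{Aut}(\mathbb C/\mathbb C_0)$ acts transitively on very general points. An irreducible subvariety containing one such point contains a Zariski dense set of them. Very general points of $X$ lie outside $\Sigma$.

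An *$L$-divisor* is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}L$. For very general $x$ and $t>0$, put
$$B(x,t)=\bigcap_{\operatorname{mult}_xD\ge t}\operatorname{Supp}D,\qquad \varepsilon_i=\inf\{t:\dim_xB(x,t)\ge i\}.$$
Here $D$ runs over $L$-divisors, and an empty intersection is $X$. The sets $B(x,t)$ increase with $t$. The numbers $\varepsilon_1\le\dots\le\varepsilon_n$ are finite and, by transitivity, independent of $x$. They are the successive minima of [AI], in reverse order.

We have
$$1/a\le\varepsilon_1\le2nr.\tag{2}$$
For the lower bound, the members of $|aL|$ through $x$ have finite base locus. For the upper bound, apply (MM) to a general complete intersection curve through $x$. This gives a curve through $x$ of $L$-degree at most $2nr$, and that curve lies in $B(x,t)$ for $t>2nr$.

**Lemma 3.1.** *Let $x,y$ be very general.*

1. *The graded space spanned by the leading forms at $y$ of sections of $mL$ is closed under partial differentiation.*
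2. *If $y\in B(x,t)$, then every $L$-divisor $D$ satisfies $\operatorname{mult}_yD\ge\operatorname{mult}_xD-t$. In particular, $B(y,t')\subset B(x,t+t')$.*

*Proof.* Choose an affine open set with a trivialization of $L$ and étale coordinates $u_1,\dots,u_n$, all defined over $\mathbb C_0$. It contains $x$ and $y$. The numbers $u_l(y)$ are algebraically independent over $\mathbb C_0$. Hence there are $\mathbb C_0$-derivations $\partial_i$ of $\mathbb C$ with $\partial_i(u_l(y))=\delta_{il}$.

These derivations act, through the scalars, on $H^0(X,mL)$ and on the local rings at $x$ and $y$. By the Leibniz rule, they lower orders of vanishing by at most one.

The parameters $z_l=u_l-u_l(y)$ satisfy $\partial_iz_l=-\delta_{il}$. So if a section $s$ has leading form $P(z)$ of degree $q$ at $y$, then
$$\partial_is\equiv-\partial P/\partial z_i\pmod{\mathfrak m_y^q}.$$
This proves the first assertion.

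It also shows that some $q$-fold derivative $s'$ of $s$ does not vanish at $y$. If $y\in B(x,t)$, this forces
$$mt>\operatorname{mult}_xs'\ge\operatorname{mult}_xs-q,$$
which proves the second. ∎

For rational $t>0$, let $\operatorname{vol}(t)$ be the volume of $L-tE_x$, where $E_x$ is the exceptional divisor of the blow-up of $x$.

**Lemma 3.2** (cf. [AI]). *For $1\le k\le n$,*
$$L^n-\operatorname{vol}(t)\le n^k\varepsilon_1\cdots\varepsilon_k\,t^{n-k}.$$
*In particular, $L^n\le n^n\varepsilon_1\cdots\varepsilon_n$.*

*Proof.* Choose $t_i>\varepsilon_i$. The tangent cone $T_i$ of $B(x,t_i)$ at $x$ has dimension at least $i$. Choose linear coordinates on $T_xX$ such that $(z_1,\dots,z_i):T_i\to\mathbb A^i$ is dominant for every $i$.

Order monomials lexicographically with $z_n>\dots>z_1$. Let $S_m\subset\mathbb N^n$ be the set of exponents of the largest monomials of leading forms of sections of $mL$. By Lemma 3.1, $S_m$ is closed under decreasing coordinates.

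If $\alpha\in S_m$, then $(\alpha_1,\dots,\alpha_i,0,\dots,0)\in S_m$. A form with this largest monomial involves only $z_1,\dots,z_i$, so it does not vanish identically on $T_i$. Its degree is therefore less than $mt_i$. In particular, $\alpha_i<mt_i$.

When $mt$ is an integer, the codimension of $H^0(mL\otimes\mathfrak m_x^{mt})$ in $H^0(mL)$ is thus
$$\#\{\alpha\in S_m:|\alpha|<mt\}\le\prod_{i\le k}(mt_i+1)\binom{mt+n-k}{n-k}.$$
Let $m\to\infty$ and $t_i\to\varepsilon_i$, and use $n!/(n-k)!\le n^k$. For the last assertion take $k=n$ and $t>\varepsilon_n$. ∎

A gap between consecutive minima makes chains of base loci close up into a fibration.

**Proposition 3.3.** *Suppose that $1\le k<n$ and $\varepsilon_{k+1}>n\varepsilon_k$. Then there are a smooth projective variety $Z$ of dimension $n-k$ and an integral subvariety $\mathcal X\subset X\times Z$, both defined over $\mathbb C_0$, with $\mathcal X$ flat over $Z$ and birational to $X$.*

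*For very general $z\in Z$, the fibre $F=\mathcal X_z$ is integral and contains a very general point $x$ of $X$, and:*

1. *$\operatorname{mult}_FD\ge\operatorname{mult}_xD-\varepsilon_k$ for every $L$-divisor $D$;*
2. *$d:=L^k\cdot F\le3n^k\varepsilon_1\cdots\varepsilon_k$;*
3. *the maximal ideal of $\mathcal O_{X,F}$ is generated by $n-k$ sections of $(n+1)H$.*

*Proof.* **The fibration.** Choose $t_0$ with $\varepsilon_k<t_0<\varepsilon_{k+1}/2$. Let $F$ be a $k$-dimensional component of $B(x,t_0)$ through $x$. It is also a component of $B(x,2t_0)$.

Let $y\in F$ be a very general point of $X$ lying on no other component of $B(x,2t_0)$. By Lemma 3.1, $B(y,t_0)\subset B(x,2t_0)$. Since $\dim_yB(y,t_0)=k$, the only component of $B(y,t_0)$ through $y$ is $F$.

By transitivity, $B(x,t_0)$ has a unique component $F_x$ through $x$, for every very general $x$. It is independent of $t_0$, and $F_y=F_x$ for a dense set of $y\in F_x$.

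By uniqueness, the Hilbert point of $F_x$ is fixed by $\operatorname{Aut}(\mathbb C/\mathbb C_0(x))$, so it is defined over $\mathbb C_0(x)$. Thus $x\mapsto[F_x]$ is a rational map $X\dashrightarrow\operatorname{Hilb}(X)$ over $\mathbb C_0$. Its fibre through $x$ is contained in $F_x$ and dense in it.

Let $Z$ resolve the closure of the image, and let $\mathcal X$ be the pullback of the universal family. It is flat with integral generic fibre, hence integral. The graph of the rational map is dense in it, so it is birational to $X$.

**Assertion 1.** Apply Lemma 3.1 to the very general points on $F$, and let $t_0\to\varepsilon_k$.

**Assertion 2.** Fix a rational $t\in(n\varepsilon_k,\varepsilon_{k+1})$ and put $u=t-\varepsilon_k$. For sufficiently divisible $m$, the system $\mathfrak d_m=|mL\otimes\mathfrak m_x^{mt}|$ has base locus $B(x,t)$. This locus has $F$ as a component, and all members of $\mathfrak d_m$ have multiplicity at least $mu$ along $F$.

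Let $mP_m$ be the free part of $\mathfrak d_m$ on a resolution. Intersect $n-k$ general members of $\mathfrak d_m$ with $k$ general members of a very ample system $|lL|$. Outside the base locus we get $m^{n-k}l^k\,P_m^{n-k}L^k$ points. On $F$ we get $l^kd$ isolated points, each of multiplicity at least $(mu)^{n-k}$. By (Béz),
$$P_m^{n-k}L^k+u^{n-k}d\le L^n.$$

Both $P_m$ and $L$ are nef, and $L-P_m$ is effective, so $P_m^n\le P_m^{n-k}L^k$. Since $t<\varepsilon_n$, the divisor $L-tE_x$ is big, and Fujita approximation gives $\sup_mP_m^n=\operatorname{vol}(t)$. Lemma 3.2 now yields
$$d\le n^k\varepsilon_1\cdots\varepsilon_k\,(t/u)^{n-k}.$$
Finally, $(t/u)^{n-k}\le(n/(n-1))^{n-1}<3$.

**Assertion 3.** Let $\mathfrak b$ be the base ideal of $\mathfrak d_m$. Let $\lambda/m$ be its log canonical threshold in the regular local ring $\mathcal O_{X,F}$. By (2),
$$\lambda\le(n-k)/u\le1/\varepsilon_k\le a.$$

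Consider $\mathcal J=\mathcal J((X,\Delta);\mathfrak b^{\lambda/m})$. In $\mathcal O_{X,F}$ it is a proper radical ideal cosupported at the closed point, so it is the maximal ideal.

Nadel vanishing gives $H^i(\mathcal J\otimes\mathcal O(lH))=0$ for $i,l\ge1$. By regularity, $\mathcal J\otimes\mathcal O((n+1)H)$ is globally generated. Choose $n-k$ sections giving a basis of the cotangent space of $\mathcal O_{X,F}$. ∎

## 4. Horizontal rational curves

Keep the situation of Proposition 3.3. Choose a log resolution $\mu:X'\to X$ of $(X,\Delta)$ over $\mathbb C_0$ that factors through $\mathcal X$. Let $\pi:X'\to Z$ be the induced morphism, and write
$$K_{X'}+\Delta'=\mu^*(K_X+\Delta).$$

For very general $z$, the fibre $F'=\pi^{-1}(z)$ is a resolution of $F$. Put $\Delta_{F'}=\Delta'|_{F'}$. By generic smoothness and adjunction,
$$(F',\Delta_{F'})\text{ is sub-klt},\qquad r(K_{F'}+\Delta_{F'})\sim-L.\tag{3}$$

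Let $M=\pi_*(L^{k+1})$, a divisor class on $Z$. For a morphism $C\to Z$ from a smooth projective curve, flatness gives
$$M\cdot C=L^{k+1}\cdot(\mathcal X\times_ZC).$$
So $M$ is nef. If the morphism is nonconstant and its image contains a very general point, then $\mathcal X\times_ZC$ is integral and its image in $X$ has dimension $k+1$. In that case $M\cdot C>0$.

**Proposition 4.1.** *Let $0<c<1/r$ be rational. Suppose that $(F',\Delta_{F'}+cE)$ is sub-klt for every very general $z$ and every effective $E\sim_{\mathbb Q}L|_{F'}$. Then some rational curve $R\subset Z$ through a very general point satisfies*
$$M\cdot R\le2(n-k)(k+1)\,d/c.$$
*Consequently,*
$$\varepsilon_{k+1}\le\varepsilon_k+2(n-k)(k+1)/c.$$

*Proof.* Let $C\subset X$ be a general complete intersection curve through a very general point. It is smooth and lies in the open set over which $\mu$ is an isomorphism. Regard it as a curve in $X'$; it is not contracted by $\pi$. We claim that
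$$-K_Z\cdot C\ge\frac{c\,(M\cdot C)}{(k+1)d}.\tag{4}$$

**Step 1: an evaluation map.** Write $\Delta'=\Gamma-N$, where $N=-\lfloor\Delta'\rfloor$. Both $\Gamma$ and $N$ are effective. The divisor $N$ is $\mu$-exceptional, so it is disjoint from $C$.

Let $Y_0$ be the reduced component of $X'\times_ZC$ that dominates $C$. It is smooth over a dense open set $C^\circ\subset C$, and the inclusion $C\subset X'$ gives it a section. Let $Y\to Y_0$ be a resolution that is an isomorphism over $C^\circ$. Denote the projections by $h:Y\to X'$ and $f:Y\to C$.

Pull back the $n-k$ local equations of the diagonal of $Z\times Z$ to $X'\times C$. Wedging with their differentials defines
$$\Omega^{k+1}_{Y_0}\longrightarrow(\omega_{X'/Z}\boxtimes\omega_C)|_{Y_0}.$$
This map is an isomorphism over $C^\circ$. By Lemma 2.2 it extends to the canonical sheaf of $Y_0^\nu$, which contains the direct image of $\omega_Y$.

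Put $\mathcal N=\omega_Y\otimes h^*\mathcal O(N-K_{X'/Z})$. Apply the extended map and restrict to the section, lifted to $Y_0^\nu$. We obtain
$$\mathrm{ev}:f_*\mathcal N\longrightarrow\omega_C\otimes\mathcal O(N)|_C=\omega_C.$$

**Step 2: vanishing.** Let $\Phi$ be a fibre of $f$, and choose a rational number
$$0<t<\frac{M\cdot C}{(k+1)d}.$$
On $Y$ we have $L^{k+1}=M\cdot C$ and $L^k\Phi=d$. By (Siu), there is an effective $E\sim_{\mathbb Q}L-t\Phi$. Put
$$\mathcal V=f_*\big(\mathcal N\otimes\mathcal J(Y,h^*\Gamma+cE)\big).$$

All but countably many points of $C$ map to very general points of $Z$. The hypothesis, together with generic smoothness on a log resolution, shows that $(Y,h^*\Delta'+cE)$ is sub-klt over a dense open subset of $C$.

Over that subset, a local equation of $h^*N$ belongs to $\mathcal J(Y,h^*\Gamma+cE)$. Over $C^\circ$ we have $\mathcal N\cong h^*\mathcal O(N)\otimes f^*\omega_C$, and the canonical section of $\mathcal O(N)$ vanishes nowhere on $C$. Hence $\mathrm{ev}|_{\mathcal V}\ne0$.

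Every nonzero subsheaf of $\omega_C$ has nonzero $H^1$, and $H^1$ is right exact on a curve. Therefore $H^1(C,\mathcal V)\ne0$.

On the other hand,
$$\mathcal N-K_Y-(h^*\Gamma+cE)\equiv(1/r-c)L+(ct+K_Z\cdot C)\Phi.$$
If $ct+K_Z\cdot C\ge0$, this class is nef and big. Nadel vanishing and the Leray spectral sequence then give $H^1(C,\mathcal V)=0$, a contradiction. So $-K_Z\cdot C>ct$, and (4) follows.

Applying (MM) to $C\to Z$ gives the required curve $R$ through a very general point $z$.

**Step 3: the swept locus.** Let $\widetilde S=\mathcal X\times_ZR^\nu$, and let $S$ be its image in $X$. Then $S$ is irreducible of dimension $k+1$. It contains $F=\mathcal X_z$, and hence the point $x$ of Proposition 3.3.

Suppose that an $L$-divisor $D$ does not contain $S$. Its pullback to $\widetilde S$ contains the fibre $F$ with coefficient at least $\operatorname{mult}_FD$. Intersecting with $L^k$ gives
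$$M\cdot R\ge d\operatorname{mult}_FD\ge d(\operatorname{mult}_xD-\varepsilon_k).$$
Thus $S\subset B(x,t)$ whenever $t>\varepsilon_k+(M\cdot R)/d$. This proves the bound on $\varepsilon_{k+1}$. ∎

## 5. An almost linear bound for thresholds

**Theorem 5.1.** *Let $F$ be a normal projective variety of dimension $k\ge1$. Let $L$ be an ample Cartier divisor with $mL$ globally generated for all $m\ge a$, and put $H=(a+1)L$. Suppose that:*

* *$(F,\Delta_F)$ is sub-klt, $r\Delta_F$ is integral, and $r(K_F+\Delta_F)\sim-L$;*
* *$\Theta$ is an effective integral divisor with $K_F+\Theta\sim eH$ for an integer $e\ge1$;*
* *every component of $\Delta_F$ with non-integral coefficient lies in $\Theta$.*

*Put $b=e+k+1$ and $W=(5b)^kH^k$. Then $(F,\Delta_F+cE)$ is sub-klt for every effective $E\sim_{\mathbb Q}L$ and every $0\le c\le1/(rW\lg W)$.*

The proof shows that a threshold determines an eigenvalue of monodromy on a space of small dimension. This bounds its denominator. We need two lemmas.

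**Lemma 5.2.** *Let $T$ be smooth of pure dimension $m$, with a finite unramified morphism to $\mathbb A^N$. A general linear function $\ell$ has finitely many critical points on $T$. Their number is at least $\dim H_c^m(T,\mathcal L)$, for every rank one local system $\mathcal L$.*

*Proof.* This is the classical Lefschetz argument. The case $m=0$ is clear, so assume $m\ge1$.

The pairs $(y,\ell)$ with $d(\ell|_T)_y=0$ form a vector bundle over $T$ whose total space has dimension $N$. By generic smoothness, a general $\ell$ has finitely many critical points, all nondegenerate.

Choose a smooth compactification $\overline T\to\mathbb P^N$ with simple normal crossing boundary. By finiteness, the boundary is the preimage of the hyperplane at infinity $z_0=0$. By Bertini, $\{\ell=0\}$ is transverse to every boundary stratum. The same then holds for every $\{\ell=sz_0\}$ with $s\in\mathbb C$.

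These divisors form a proper family over $\mathbb C$ which, near the boundary, is smooth with relative normal crossing boundary. By Ehresmann's theorem and the Morse lemma, $T$ is obtained up to homotopy from a smooth fibre of $\ell$ by attaching one $m$-cell for each critical point.

That fibre is affine of dimension $m-1$, so it has the homotopy type of a complex of dimension at most $m-1$. Hence the number of critical points bounds $\dim H_m(T,\mathcal L)$. Poincaré duality identifies this group with $H_c^m(T,\mathcal L)$. ∎

**Lemma 5.3.** *Let $Y$ be smooth and projective of pure dimension $k$, with an action of the group $\mu_r$ of $r$-th roots of unity. Let $f:Y\to\mathbb P^1$ be invariant and nonconstant on each component, and let $V\subset Y$ be an invariant dense open set. Let $\eta\neq0$ be a rational $k$-form that is regular on $f^{-1}(\mathbb A^1)$ and transforms by a character $\chi$. Put*
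$$\gamma=\sup\Big\{s:\int_{|f|<1}|f|^{-2s}|\eta|^2<\infty\Big\}.$$
*Then $\gamma$ is rational. The denominator $q$ of $r\gamma$ satisfies*
$$\varphi(q)\le\dim H_c^{k-1}(V_t,\mathbb C)^\chi$$
*for general $t$, where $\varphi$ is Euler's function and $V_t=V\cap f^{-1}(t)$.*

*Proof.* Work over a small punctured disc about $0$. Let $I_t$ be the $\chi$-eigenspace in the image of
$$H_c^{k-1}(V_t,\mathbb C)\to H^{k-1}(Y_t,\mathbb C).$$
These spaces form a local system defined over $\mathbb Q(\zeta_r)$. It carries the flat Hermitian intersection form $\langle\ ,\ \rangle$.

The class $\xi(t)$ of the holomorphic form $(\eta/df)|_{Y_t}$ lies in $I_t$. Indeed, its restriction to $Y_t\setminus V_t$ lies in step $k-1$ of the Hodge filtration. That step is zero because $\dim(Y_t\setminus V_t)\le k-2$ [D2, 8.2.4].

The Gauss–Manin connection has regular singularities and quasi-unipotent local monodromy [D1]. So in a multivalued flat frame of $I$ we can write
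$$\xi(t)=t^{\mathsf R}u(t).$$
Here $u(t)=\sum u_lt^l$ is meromorphic at $0$, the eigenvalues of $\mathsf R$ lie in $\mathbb Q\cap[0,1)$, and $\mathsf T=\exp(2\pi i\mathsf R)$ is the monodromy for one orientation of the circle.

Since $\mathsf T$ preserves the Hermitian form, its distinct generalized eigenspaces are orthogonal, and the logarithm of its unipotent part is skew-adjoint. Thus $\mathsf R$ is self-adjoint. Up to a positive constant,
$$\int_{Y_t}|\eta/df|^2=\big\langle|t|^{2\mathsf R}u(t),u(t)\big\rangle.$$

The average of this function over $|t|=\rho$ is
$$\sum_l\rho^{2l}\big\langle\rho^{2\mathsf R}u_l,u_l\big\rangle.$$
This is a finite sum of convergent Laurent series in $\rho^2$, multiplied by terms $\rho^{2\alpha_0}(\log\rho)^i$ with $\alpha_0$ an eigenvalue of $\mathsf R$. It is positive, so it is asymptotic to a positive multiple of $\rho^{2\alpha}|\log\rho|^i$, where $e^{2\pi i\alpha}$ is an eigenvalue of $\mathsf T$. By Fubini, $\gamma=\alpha+1$.

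Hence $e^{2\pi i\gamma}$ has degree at most $\dim I_t$ over $\mathbb Q(\zeta_r)$. The extension it generates is $\mathbb Q(\zeta_{rq})$, of degree $\varphi(rq)/\varphi(r)\ge\varphi(q)$. ∎

*Proof of Theorem 5.1.* Write $A=A_{\Delta_F}$.

**Step 1: replace $E$ by a member of $|bH|$.** On a resolution $F'\to F$, the sheaves $\mathcal O(K_{F'}+lH)\otimes\mathcal J(F',E)$ have no higher cohomology for $l\ge1$. Their Euler characteristic is a polynomial of degree $k$ in $l$. So one of them, with $1\le l\le k+1$, has a nonzero section. Multiplying by sections of $H$, we obtain a nonzero section $\sigma$ for $l=k+1$.

Regard $\sigma$ as a twisted top form. By the definition of the multiplier ideal, $1+\operatorname{ord}_v\sigma>v(E)$ for every $v$. The effective divisor $G=\operatorname{div}_F\sigma+\Theta$ belongs to $|bH|$, and
$$1+\operatorname{ord}_v\sigma=v(G)+A_\Theta(v).$$

The coefficients of $\Delta_F$ are less than $1$, so its positive coefficients are non-integral. Thus $\Theta\ge\Delta_F$, and $A_\Theta\le A$. Let $\gamma>0$ be the log canonical threshold of $G$ with respect to $(F,\Delta_F)$. Then
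$$v(E)<v(G)+A(v)\le(1+1/\gamma)A(v).\tag{5}$$
It remains to prove that $1+1/\gamma\le rW\lg W$.

**Step 2: express $\gamma$ by a pluricanonical form.** Choose general sections $x_0,\dots,x_k$ of $H$. They define a finite morphism $p:F\to\mathbb P^k$. Put $H_0=\operatorname{div}x_0$, and choose a general $D_1\in|aL|$. There are a rational function $f$ and a rational $r$-canonical form $\omega$ with
$$\operatorname{div}f=G-bH_0,\qquad \operatorname{div}\omega=D_1-H_0-r\Delta_F.$$
For every $v$, put
$$A_\omega(v):=1+\frac{\operatorname{ord}_v\omega}{r}=A(v)+\frac{v(D_1)-v(H_0)}r.$$

Let $0\le s<\gamma$. By Bertini on a log resolution, all log discrepancies of $(F,\Delta_F+sG+H_0)$ are positive, except at the components of $H_0$. Those components have $v(f)<0$. Therefore
$$A_\omega(v)-s\,v(f)\ge A_{\Delta_F+sG+H_0}(v)>0\quad\text{whenever }v(f)\ge0.\tag{6}$$
A fixed divisor $v_0$ computing $\gamma$ has $v_0(D_1)=v_0(H_0)=0$, by generality. Hence
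$$A_\omega(v_0)=\gamma\,v_0(f),\qquad v_0(f)>0.\tag{7}$$

**Step 3: an étale cover of a controlled open set.** Put $\mathcal R_l=H^0(F,\mathcal O(lH_0))\subset\mathbb C(F)$ and $y_i=x_i/x_0\in\mathcal R_1$. Note that $f\in\mathcal R_b$.

Choose a rational $k$-vector field $\theta$ with divisor $\Theta-eH_0$, and define
$$\{f_1,\dots,f_k\}=\theta(df_1\wedge\dots\wedge df_k).$$
If $f_i\in\mathcal R_{l_i}$, the wedge product has a pole of order at most $1+\sum l_i$ along $H_0$, and no other poles. So
$$\{f_1,\dots,f_k\}\in\mathcal R_{e+1+\sum l_i}.\tag{8}$$

In particular, $w_1=\{y_1,\dots,y_k\}$ lies in $\mathcal R_b$. Outside $H_0$, its divisor is $\Theta$ plus the ramification divisor of $p$. Since $2H-D_1\sim(a+2)L$, there is also a nonzero $w_2\in\mathcal R_2$ vanishing on $D_1$. Put
$$w=w_1w_2\in\mathcal R_{b+2},\qquad U=\{x_0\ne0,\ w\ne0\}.$$

By purity, $p$ is étale on $U$, so $U$ is smooth. On $U$ the divisor $\Delta_F$ is integral, and $\omega$ trivializes $\mathcal O_U(K_U+\Delta_F)^{\otimes r}$. Its $r$-th roots form an étale $\mu_r$-torsor $V\to U$, possibly disconnected. The tautological root $\eta$ is a rational $k$-form that transforms by a character $\chi$.

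Choose a smooth equivariant projective compactification $Y$ of $V$ on which $f$ is a morphism. If a divisor $P$ over $Y$ restricts to the valuation $l\cdot v$ on $\mathbb C(F)$, then
$$1+\operatorname{ord}_P\eta=lA_\omega(v),\qquad \operatorname{ord}_Pf=l\,v(f).$$
By (6) with $s=0$, the form $\eta$ is regular on $f^{-1}(\mathbb A^1)$. By (6) and (7), applied on a log resolution, the integrability threshold in Lemma 5.3 equals $\gamma$.

Let $q$ be the denominator of $r\gamma$. That lemma gives
$$\varphi(q)\le\dim H_c^{k-1}(U_t,\mathcal L)\tag{9}$$
for general $t$, where $U_t=U\cap\{f=t\}$ and $\mathcal L$ is a rank one local system.

**Step 4: count critical points.** For general $t$, the differential $df$ vanishes nowhere on $U_t$. The morphism
$$(y_1,\dots,y_k,1/w):U_t\to\mathbb A^{k+1}$$
is finite and unramified. By Lemma 5.2, the right side of (9) is at most the number of critical points on $U_t$ of a general function
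$$\ell=\sum_{i=1}^k\lambda_iy_i+\lambda_0/w.$$

After a general linear change of the $y_i$, the functions $y_1,\dots,y_{k-1},f$ are local coordinates at each of these finitely many points. The points are therefore isolated solutions of $f=t$ and the $k-1$ equations
$$w^2\{y_1,\dots,y_{i-1},\ell,y_{i+1},\dots,y_{k-1},f\}=0,\qquad1\le i<k.$$

We have $w^2d\ell=w^2\sum\lambda_i\,dy_i-\lambda_0\,dw$. By (8), the left sides lie in
$$w^2\mathcal R_{2b-1}+\mathcal R_{3b}\subset\mathcal R_{4b+3}.$$
Since $b\ge3$, (Béz) gives
$$\varphi(q)\le\beta:=b(4b+3)^{k-1}H^k\le W/5.$$

**Step 5: conclude.** We use the elementary inequalities $q\le2\varphi(q)^2$ and $q/\varphi(q)\le1+\lg q$. The second holds because $q$ has at most $\lg q$ prime factors and the $i$-th of them is at least $i+1$.

Together they give $q\le2\beta\lg(2\beta)$. Since $\gamma\ge1/(rq)$,
$$1+1/\gamma\le1+2r\beta\lg(2\beta)\le rW\lg W.$$
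The theorem now follows from (5). ∎

## 6. Proof of Theorem 1.1

Put
$$\kappa=r'(2n)^6,\qquad P_k=\prod_{i\le k}\max(1,\varepsilon_i),\qquad Q_k=\kappa^kP_k.$$

**Lemma 6.1.** *If $1\le k<n$ and $\varepsilon_{k+1}>n\varepsilon_k$, then*
$$\varepsilon_{k+1}\le\varepsilon_k+2(n-k)(k+1)\,rW\lg W$$
*for some $W$ with $2\le W\le2^{-k}Q_k$.*

*Proof.* Take a very general fibre $F$ from Proposition 3.3. We check the hypotheses of Theorem 5.1 on its normalization $F^\nu$.

Let $\Delta_F$ be the pushforward of $\Delta_{F'}$ to $F^\nu$. By (3), $r(K_{F^\nu}+\Delta_F)\sim-L$, and the morphism $(F',\Delta_{F'})\to(F^\nu,\Delta_F)$ is crepant. Hence $(F^\nu,\Delta_F)$ is sub-klt. A component of $\Delta'$ with non-integral coefficient maps into $\operatorname{Sing}X\cup\operatorname{Supp}\Delta$. So every such component of $\Delta_F$ maps into $\Sigma$.

The divisor $\Theta_X$ gives a homomorphism $\theta_X:\Omega_X^n\to\mathcal O(jH)$ that is an isomorphism at the generic point of $F$. Let $s_1,\dots,s_{n-k}$ be the sections from Proposition 3.3(3). Lifting forms locally from $F$ to $X$, define
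$$\Omega_F^k\to\mathcal O_F\big((j+(n-k)(n+1))H\big),\qquad \alpha\mapsto\theta_X(ds_1\wedge\dots\wedge ds_{n-k}\wedge\widetilde\alpha)|_F.$$
This is well defined and nonzero, because $F$ is integral, the $s_i$ vanish on it, and their differentials form a basis of its generic conormal space.

By Lemma 2.2, it gives an effective integral divisor $\Theta_1$ with
$$K_{F^\nu}+\Theta_1\sim\big(j+(n-k)(n+1)\big)H.$$
Since $F\not\subset\Sigma$, we may take $\Theta=\Theta_1+\Sigma|_{F^\nu}$. Theorem 5.1 then applies with
$$b=2j+(n-k+1)(n+1)+k+1\le r'(n+1)(n+2)\le3r'n^2.$$

As $a+1\le n^2$, Proposition 3.3(2) gives
$$W\le(15r'n^4)^kd\le3(15r'n^5)^kP_k\le2^{-k}Q_k.$$

Every effective $E\sim_{\mathbb Q}L$ on $F'$ is pulled back from $F^\nu$. So Proposition 4.1 applies with every positive rational $c\le1/(rW\lg W)$. Let $c$ tend to this bound. ∎

We now prove by induction that
$$Q_k\le\Lambda^{2^k-1}\qquad(1\le k\le n).\tag{10}$$
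For $k=1$, (2) gives $Q_1\le(2n)^7rr'\le\Lambda$.

Assume (10) for some $k<n$. If $\varepsilon_{k+1}\le n\varepsilon_k$, then $\max(1,\varepsilon_{k+1})\le Q_k$. Otherwise Lemma 6.1 applies, and
$$W\lg W\le2^{-k}\Lambda^{2^k-1}\cdot2^k\lg\Lambda=\Lambda^{2^k-1}\lg\Lambda.$$
Since $2(n-k)(k+1)\le\frac98n^2$, in both cases
$$\max(1,\varepsilon_{k+1})\le2n^2r\,\Lambda^{2^k-1}\lg\Lambda.$$

Also,
$$\lg\Lambda\le10\lg(2n)+3\lg r\le2(2n)^2\lg(2r),$$
so $2n^2r\kappa\lg\Lambda\le\Lambda$. Therefore
$$Q_{k+1}\le\Lambda\cdot\Lambda^{2(2^k-1)}=\Lambda^{2^{k+1}-1}.$$
This proves (10).

**Assertion 1.** By Lemmas 2.1 and 3.2, the embedding given by $(n+1)H$ has degree
$$\big((n+1)(a+1)\big)^nL^n\le\big(n(n+1)(a+1)\big)^nP_n\le Q_n\le\Lambda^{2^n-1}.$$
In particular, $L^n\le\Lambda^{2^n-1}$. The bound for $r\Delta$ follows from $r\Delta\le\Sigma$ and $j+n+1\le2r(n+1)$.

**Assertion 2.** Apply Theorem 5.1 to $(X,\Delta)$ itself, with $\Theta=\Theta_X$ and $E=rD$. Here $b=j+n+1\le3r'n^2$, so
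$$W\le(15r'n^5)^nP_n\le2^{-n}Q_n.$$
Thus $(X,\Delta+D/(W\lg W))$ is klt, and $W\lg W\le\Lambda^{2^n-1}\lg\Lambda$. ∎

## 7. Proof of Corollary 1.2

The upper bound is Theorem 1.1 with $\Delta=0$. For the lower bound we use known Sylvester-type examples [BKN, Bä].

Define $t_1=r$ and $t_{i+1}=t_i(t_i+1)$. Then
$$t_n=r\prod_{i<n}(t_i+1),\qquad \sum_{i<n}\frac1{t_i+1}+\frac1{t_n}=\frac1r.$$
Consider
$$X=\mathbb P\Big(1,1,\frac{2t_n}{t_1+1},\dots,\frac{2t_n}{t_{n-1}+1}\Big).$$
This is a well-formed weighted projective space, hence a klt Fano variety. Its weights sum to $2t_n/r$, and each divides $2t_n$. So $-rK_X=\mathcal O(2t_n)$ is Cartier.

Dividing $(2t_n/r)^n$ by the product of the weights gives
$$(-K_X)^n=\frac{2t_n^2}{r^{n+1}}.$$
Finally, $t_n\ge(r^2+r)^{2^{n-2}}$. This proves the lower bound, and both asymptotic statements follow. ∎

## References

* **[ACO]** M. Andreatta, E. Chierici, G. Occhetta, *Generalized Mukai conjecture for special Fano varieties*, Cent. Eur. J. Math. 2 (2004).
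* **[ADK]** C. Araujo, S. Druel, S. Kovács, *Cohomological characterizations of projective spaces and hyperquadrics*, Invent. Math. 174 (2008).
* **[AI]** F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020).
* **[Bä]** A. Bäuerle, *Sharp volume and multiplicity bounds for Fano simplices*.
* **[BKN]** G. Balletti, A. Kasprzyk, B. Nill, *On the maximum dual volume of a canonical Fano polytope*, Forum Math. Sigma 10 (2022).
* **[B1]** C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
* **[B2]** C. Birkar, *Anticanonical volume of Fano 4-folds*.
* **[De]** O. Debarre, *Higher-Dimensional Algebraic Geometry*, Springer, 2001.
* **[D1]** P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
* **[D2]** P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
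* **[Fu]** W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
* **[HMX]** C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
* **[JZ]** C. Jiang, Y. Zou, *An effective upper bound for anti-canonical volumes of singular Fano threefolds*.
* **[K1]** J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
* **[K2]** J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62, Part 1 (1997).
* **[KMM]** J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
* **[La]** R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
* **[Se]** A. Seidenberg, *Derivations and integral closure*, Pacific J. Math. 16 (1966).
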